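\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\claim}[1]{\par\medskip\noindent{\bf Claim #1.}}
\newcommand{\pfclaim}[1]{\par{\it Proof of Claim #1.}}
\newcommand{\done}{\hfill$\triangledown$\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\title[Soliton resolution with a potential step]{Half-line nonlinear Fourier transforms and soliton resolution for the NLS equation with a potential step}
\author{Claude}
\date{Autonomous unpublished manuscript}

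\begin{document}
\begin{abstract}
\noindent
The inverse scattering transform for the focusing cubic Schr\"odinger equation breaks down when a potential is added. We prove that soliton resolution survives if the potential is a monotone step, of any height and of any shape on a bounded interval. Every solution with initial data in $H^1(\R)$ is, as $t\to\infty$, a sum of reflected and transmitted solitons and bound states of solitons, plus a remainder that tends to zero uniformly. No smallness, decay, symmetry, or spectral assumption is made. The same holds for a repulsive barrier if the mass is small. The proof treats the two sides of the step as integrable quarter plane problems with unknown boundary values, and constructs their nonlinear Fourier transforms from a square integrable Dirichlet trace alone.
\end{abstract}

\maketitle

\noindent{\small{\sc AMS Subject Classification (2020)}: 35Q55, 35B40, 37K15, 37K40.}

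\noindent{\small{\sc Keywords}: Soliton resolution, nonlinear Fourier transform, non-integrable perturbation.}

\section{Introduction}
Solutions of nonlinear dispersive equations are expected to break up, for large times, into solitary waves and a remainder that disperses. This is the soliton resolution conjecture. For integrable equations it can be approached through the Lax operator: see \cite{BJM} for the focusing nonlinear Schr\"odinger (NLS) equation with generic data in a weighted space, and \cite{GGM} for the Benjamin--Ono equation. Without integrability, large data results are rare. The best known ones concern radial energy-critical waves \cite{DKM}, whose solitons do not travel.

A simple way to lose the integrability of NLS is to let the medium vary:
\begin{align}\label{main}
iu_t+u_{xx}+2\gamma(x)|u|^2u-V(x)u=0,\qquad x\in\R.
\end{align}
We assume that $V$ and $\gamma$ take constant values $V_\pm$ and $\gamma_\pm>0$ for $\pm x\geq R$. Equation (\ref{main}) is the standard model for a light beam at the interface of two self-focusing media. Formal and numerical studies \cite{AMN,Fr} show that an incoming soliton can split into reflected solitons, transmitted solitons, and radiation. Thus the solitons present at large times cannot be read off from the initial spectrum. The rigorous results closest to ours are of three kinds:
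\begin{enumerate}[1.]
\item \emph{No solitons.} For the cubic equation with a potential, asymptotics are known for data that are small in a weighted space \cite{GPR,MMS}. Large data are treated in \cite{DZ,CLT} for weak perturbations of the defocusing cubic equation, and in \cite{FV} for steplike potentials and defocusing powers above five.
\item \emph{One incoming soliton.} The splitting of a fast soliton by a delta potential is described up to logarithmic times in \cite{HMZ}. A single soliton in a slowly varying monotone medium is followed for all times in \cite{Mu}.
\item \emph{Hidden integrability.} Even solutions with a delta potential solve an integrable half-line problem and are analyzed in \cite{DP}.
\end{enumerate}
The long-time behavior of a perturbed focusing NLS equation in the presence of several solitons is the theme of Problem 12 in Deift's list \cite{De}. We know of no earlier description of general solutions of (\ref{main}) for any nonconstant $V$ of the above type.

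In this paper we prove soliton resolution for (\ref{main}), for all data in $H^1(\R)$, when $V$ is nonincreasing and nonconstant and $\gamma$ is nondecreasing, for example constant. The result is Theorem \ref{mainth}. It states that
\begin{align}\label{resolution}
\lim_{t\to\infty}\ \sup_{x\in\R}\big|u(x,t)-\gamma_+^{-1/2}S^+(x,t)-\gamma_-^{-1/2}S^-(-x,t)\big|=0,
\end{align}
where $S^\pm$ are trains of finitely or infinitely many solitons with time-independent eigenvalues $\xi_j+i\eta_j$. If the $\xi_j$ are distinct, such a train has the form
\begin{align}\label{generictrain}
\sum_j2\eta_j\sech\big(2\eta_j(x-x_j(t))\big)e^{-2i\xi_jx+i\omega_j(t)},\qquad \frac{x_j(t)}{t}\to-4\xi_j.
\end{align}
Solitons of equal velocity may instead form bound states, as they do when $V=0$. We also show that the mass has a limiting velocity distribution. The same conclusions hold for a repulsive barrier if the mass is small, a condition which does not limit the number of solitons.

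Our starting point is the work of Lenells \cite{L} on the unified transform of Fokas \cite{F}. There, a solution in the quarter plane is analyzed under limited regularity and decay by means of nonlinear Fourier transforms in both $x$ and $t$. Three eigenfunctions are used, normalized at $x=\infty$, at $t=\infty$, and at the corner, and the first two define a spectral function $d(k)$. We apply this scheme in the regions $\pm x>R$, where (\ref{main}) is integrable, so that the inhomogeneity enters only through boundary values. The zeros of $d$ turn out to be the outgoing solitons. Three difficulties have to be overcome.

(a) The $t$-transforms in \cite{FIS,L} require all boundary values to be integrable in time. The lack of control of the Neumann value is a well-known obstacle even when the Dirichlet value is prescribed, see \cite[Problem 14]{De} and \cite{AK}. Here neither is prescribed. We use the fact that the Neumann value drops out of the equation for the \emph{length} of an eigenfunction. This gives the inequality (\ref{key}), and with it the whole construction, as soon as the Dirichlet value is in $L^2(dt)$.

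(b) Monotonicity of the momentum, which is also used in \cite{Mu}, gives a square integrable trace only at some point inside the step. We move this information to $x=\pm R$ by combining a virial identity with a nonlinear Plancherel inequality (Theorem \ref{decayth}).

(c) The function $d$ is merely a bounded analytic function. It may have infinitely many zeros and a singular inner factor, so steepest descent is not available. We study the limits of translates of the solution instead and show that they are reflectionless, in the spirit of Remling's theorem \cite{R}. This leaves the possibility of a factor $e^{-ic/(k-k_0)}$ in their spectral function, as arises in the limit of solitons of high order \cite{BB}. We exclude it by a Wronskian argument modeled on the proof of the $abc$ theorem for polynomials; cf.\ \cite{Dy}.

Section \ref{prelsec} fixes the notation. Sections \ref{xsec} and \ref{tsec} treat the two halves of the Lax pair. Section \ref{qsec} proves soliton resolution in the quarter plane, and Section \ref{stepsec} applies it to (\ref{main}). The appendix recalls what we need about bounded analytic functions.

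\section{Preliminaries}\label{prelsec}
\subsection{Lax pair}
The equation
\begin{align}\label{nls}
iq_t+q_{xx}+2|q|^2q=0
\end{align}
is equivalent to $\mathsf U_t-\mathsf V_x+[\mathsf U,\mathsf V]=0$, the compatibility condition \cite{ZS} of the $x$-part $f_x=\mathsf Uf$ and the $t$-part $f_t=\mathsf Vf$, where
\begin{align}\label{lax}
\mathsf U=\begin{pmatrix}-ik&q\\-\bar q&ik\end{pmatrix},\qquad
\mathsf V=\begin{pmatrix}-2ik^2+i|q|^2&2kq+iq_x\\-2k\bar q+i\bar q_x&2ik^2-i|q|^2\end{pmatrix}.
\end{align}
By a \emph{quarter plane solution} we mean a bounded continuous map $t\mapsto q(\cdot,t)$ from $[0,\infty)$ to $H^1(0,\infty)$ which satisfies (\ref{nls}) in the sense of distributions for $x,t>0$. No boundary condition is imposed. We set $q=0$ for $x<0$ and write
$$g(t)=q(0,t),\qquad M=\sup_{t\geq0}\|q(\cdot,t)\|_{2}^2 .$$

\subsection{Notation}
We write
$$k=\xi+i\eta,\qquad v_k=-4\xi,\qquad\theta=kx+2k^2t,$$
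and let $\C_+=\{\eta>0\}$ and $D=\{\xi<0,\ \eta>0\}$. The Euclidean norm on $\C^2$ is $|\cdot|$, and $\|\cdot\|_p$ is the $L^p$ norm. The value of a constant $C$ may change from line to line.

Let $\cA$ be the set of analytic functions $f$ in $\C_+$ with $|f|\leq1$ and $\log|f(i\eta)|=O(1/\eta)$ as $\eta\to\infty$. If $f\in\cA$ has zeros $z_j$, repeated according to multiplicity, then
\begin{align}\label{riesz}
-\log|f(k)|^2=\sum_j\log\Big|\frac{k-\bar z_j}{k-z_j}\Big|^2+\int_\R\frac{\eta\,d\nu_f(s)}{|k-s|^2}
\end{align}
for a positive measure $\nu_f$. We put
$$\sigma_f=\nu_f+\sum_j4(\im z_j)\,\delta_{z_j}.$$
This measure on $\bar\C_+$ has finite total mass $\|\sigma_f\|$ (Lemma \ref{rieszlemma}). If $f$ is a scalar or vector valued bounded analytic function in a disk in $\C_+$ tangent to $\R$ at $k_0$, we put
$$\tau_{k_0}(f)=\liminf_{\eta\downarrow0}\ \eta\log\frac1{|f(k_0+i\eta)|}.$$
The properties of $\tau_{k_0}$ are listed in Lemma \ref{typelemma}.

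\section{Analysis of the $x$-part}\label{xsec}
In this section $q\in L^2(\R)$ does not depend on time. We indicate the potential by a subscript when necessary. The material is essentially classical, but we need it without decay assumptions.

\begin{theorem}\label{xth}
For $k\in\C_+$, the $x$-part has unique solutions $e^{ikx}m(x,k)$ and $e^{-ikx}\mu(x,k)$ with $m\to(0,1)^T$ as $x\to+\infty$ and $\mu\to(1,0)^T$ as $x\to-\infty$. They are analytic in $k$. Write $m=(\beta,\alpha)^T$ and $a(k)=\det(\mu,m)$. Then:
\begin{enumerate}[$(a)$]
\item $|m|$ is nondecreasing in $x$, $0<|m|,|\mu|\leq1$, and $\beta,\mu_2\in L^2(\R)$. Moreover $|\alpha-1|\leq\|q\|_2^2/(2\eta)$, and $m\to(0,a)^T$ as $x\to-\infty$.
\item If $e^{ikx}f$ is a solution and $f$ is bounded near $+\infty$, then $f$ is a multiple of $m$. If $e^{-ikx}f$ is a solution and $f$ is bounded near $-\infty$, then $f$ is a multiple of $\mu$.
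\item $a\in\cA$ and $\|\sigma_a\|=\|q\|_2^2$.
\item $\tau_{k_0}(m(x,\cdot))=\tau_{k_0}(\mu(x,\cdot))=0$ for all real $x$ and $k_0$.
\item If $q_n,Q\in L^2(\R)$ and $q_n\to Q$ locally uniformly, then along a subsequence $m_{q_n}(x,k)\to A(k)m_Q(x,k)$ for all $x$ and $k$, where $A$ is analytic and $|A|\leq1$.
\end{enumerate}
\end{theorem}
\begin{proof}
The equations for $m$ are
\begin{align}\label{ode}
\beta_x=-2ik\beta+q\alpha,\qquad\alpha_x=-\bar q\beta,
\end{align}
or, in integral form,
\begin{align}\label{volterra}
\beta(x)=-\int_x^\infty e^{2ik(y-x)}(q\alpha)(y)\,dy,\qquad\alpha(x)=1+\int_x^\infty\bar q\beta\,dy.
\end{align}
Young's inequality gives $\|\beta\|_{L^2(X,\infty)}\leq\|q\alpha\|_{L^2(X,\infty)}/(2\eta)$. Hence (\ref{volterra}) is solved by iteration for $\alpha\in L^\infty(X,\infty)$, analytically in $k$, once $\|q\|^2_{L^2(X,\infty)}<2\eta$. We extend the solution to $\R$ by (\ref{ode}). Since $\partial_x|m|^2=4\eta|\beta|^2$, we have $|m|\leq1$. The function $\beta$ is a convolution of two $L^2$ functions, so it vanishes at $\pm\infty$. The construction of $\mu$ is symmetric, and $(a)$ follows.

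The determinant of two solutions of (\ref{ode}) is a multiple of $e^{-2ikx}$, which is unbounded near $+\infty$. This and the symmetric statement give $(b)$ and uniqueness.

As $\eta\to\infty$, (\ref{volterra}) shows that $2\eta\beta(\cdot,i\eta)\to-q$ in $L^2$. Thus $2\eta(1-a(i\eta))\to\|q\|_2^2$, and $(c)$ follows from Lemma \ref{rieszlemma}.

The values of $m$ at two points are related by an invertible matrix which is entire in $k$. Hence $\tau_{k_0}(m(x,\cdot))$ does not depend on $x$. It is zero by Lemma \ref{typelemma}, because $m\to(0,1)^T$ boundedly. The same applies to $\mu$, which proves $(d)$.

For $(e)$, Montel's theorem gives a subsequence along which $m_{q_n}(0,\cdot)$ converges. Then $m_{q_n}$ converges for every $x$ to a solution of (\ref{ode}) with potential $Q$ which is bounded by one, and $(b)$ applies.
\end{proof}

\subsection{Solitons and bound states}
The zeros of $a_q$, repeated according to multiplicity, are the \emph{eigenvalues} of $q$. The next theorem shows that the potentials with $\nu_{a_q}=0$ are pure multisolitons.

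\begin{theorem}\label{darbouxth}
Let $Q\in L^2(\R)$ have eigenvalues $z_j=\xi_j+i\eta_j$, and suppose that $\nu_{a_Q}=0$. Then
\begin{align}\label{supbound}
\|Q\|_\infty\leq2\sum_j\eta_j.
\end{align}
If there are $N<\infty$ eigenvalues, $Q$ is an $N$-soliton, that is, it arises from the zero potential by $N$ Darboux transformations. For $N=1$,
$$Q(x)=2\eta_1\sech(2\eta_1(x-x_1))e^{-2i\xi_1x+i\omega_1},\qquad x_1,\omega_1\in\R.$$
If there are infinitely many eigenvalues, $Q$ is a uniform limit of $N$-solitons whose eigenvalues are among the $z_j$.
\end{theorem}
\begin{proof}
We use the standard Darboux transformation \cite{MS}. Let $z$ be an eigenvalue of $q\in L^2$. The vectors $m(x,z)$ and $\mu(x,z)$ span the same line; let $\Pi(x)$ be the orthogonal projection onto it. Put $K=z\Pi+\bar z(I-\Pi)$ and $\sigma_3=\operatorname{diag}(1,-1)$. If $f$ solves the $x$-part at $z$, then $(-\bar f_2,\bar f_1)^T$ solves it at $\bar z$. This gives
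$$K_x=[\mathsf U|_{k=0},K]-i[\sigma_3,K]K,$$
which says that $k-K$ maps solutions for $q$ to solutions for
$$\tilde q=q+4(\im z)\Pi_{12}.$$
By Theorem \ref{xth}$(a)$, $\Pi_{12}\in L^2$, and $\Pi$ tends to the projection onto $(0,1)^T$ at $+\infty$ and onto $(1,0)^T$ at $-\infty$. Hence $(k-K)/(k-z)$ maps $m_q,\mu_q$ to $m_{\tilde q},\mu_{\tilde q}$. Therefore
$$a_{\tilde q}(k)=\frac{k-\bar z}{k-z}\,a_q(k),\qquad\|\tilde q-q\|_\infty\leq2\im z.$$
The range of $z-K$ is that of $I-\Pi$. It is spanned by a solution $\tilde f$ for $\tilde q$ at $k=z$, and $q=\tilde q+4(\im z)\tilde f_1\overline{\tilde f_2}/|\tilde f|^2$.

Remove $z_1,\dots,z_N$ from $Q$ in this way. By Theorem \ref{xth}$(c)$, what remains has mass $4\sum_{j>N}\eta_j$. This proves (\ref{supbound}) and the statements for finite $N$.

In the infinite case, remove $z_{N+1},z_{N+2},\dots$ instead. The potentials converge uniformly to some $Q_N\in L^2$ with $\|Q-Q_N\|_\infty\leq2\sum_{j>N}\eta_j$. Theorem \ref{xth}$(a),(e)$ gives $|a_{Q_N}|\geq\prod_{j\leq N}|k-z_j|/|k-\bar z_j|$. So $a_{Q_N}$ divides this finite Blaschke product.
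\end{proof}

\begin{definition}\label{traindef}
A nonzero $Q\in L^2(\R)$ is a \emph{bound state of velocity $v$} if $\nu_{a_Q}=0$ and $v_z=v$ for all eigenvalues $z$ of $Q$.

Let $Z$ be a finite or countable family in $\C_+$, possibly empty and possibly with repetitions, with $\sum_{z\in Z}\im z<\infty$. A collection of bound states is \emph{adapted to $Z$} if their eigenvalues together make up exactly $Z$. A \emph{soliton train with spectrum $Z$} is a function $S(x,t)=\sum_lQ_l(x,t)$, $t\geq1$, where for each $t$ the $Q_l(\cdot,t)$ form a collection adapted to $Z$, with velocities $v_l$, and where
\begin{align}\label{defect}
\sum_{l\neq l'}\|Q_lQ_{l'}\|_\infty+\sum_l\big\|\min\big(1,|x/t-v_l|\big)Q_l\big\|_\infty
\end{align}
tends to zero as $t\to\infty$. The norms are taken in $x$.
\end{definition}

All these sums converge by (\ref{supbound}). The condition on (\ref{defect}) says that the bound states separate and travel with their own velocities. The grouping of eigenvalues of equal velocity may depend on $t$. If the members of $Z$ have distinct real parts, then $S$ has the form (\ref{generictrain}).

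\section{Analysis of the $t$-part}\label{tsec}
From now on $q$ is a quarter plane solution, and $m(x,t,k)=(\beta,\alpha)^T$ is the function of Theorem \ref{xth} for $q(\cdot,t)$. We write $\psi_0(k)=m(0,0,k)$.

\begin{theorem}\label{tth}
There is a continuous matrix function $\Phi(x,t,k)$, $x,t\geq0$, which is entire in $k$, solves both parts of the Lax pair in the sense of distributions, and satisfies $\det\Phi=1$ and $\Phi(0,0,k)=I$. For $k\in\C_+$ the following hold.
\begin{enumerate}[$(a)$]
\item Let $f=\Phi f_0$ with $f_0\in\C^2\setminus\{0\}$. Define $(h,\rho)$ to be one of the pairs
\begin{align}\label{pairs}
\Big(-\log|e^{-i\theta}f|^2,\ \frac{4\eta|f_1|^2}{|f|^2}\Big),\qquad\Big(\log|e^{i\theta}f|^2,\ \frac{4\eta|f_2|^2}{|f|^2}\Big).
\end{align}
Then $h$ is $C^1$ for $x,t\geq0$, $h_x=-\rho$, and for every real $s\neq v_k$,
\begin{align}\label{key}
\sgn(s-v_k)\,(h_t+sh_x)+\frac{|s-v_k|}2\,\rho\leq\frac{8\eta}{|s-v_k|}\,|q|^2.
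\end{align}
\item $\Phi\psi_0=e^{i\theta}m$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $q_x$ need not have a trace, we regularize. Let a superscript $\epsilon$ denote mollification in $x$ with a kernel that uses only values to the right of $x$. Then $\mathsf U^\epsilon$ is $C^1$, the functions $\mathsf V^\epsilon$ and $\mathsf V_x^\epsilon$ are continuous, and
$$\mathsf R^\epsilon:=\mathsf U^\epsilon_t-\mathsf V^\epsilon_x+[\mathsf U^\epsilon,\mathsf V^\epsilon]=[\mathsf U^\epsilon,\mathsf V^\epsilon]-[\mathsf U,\mathsf V]^\epsilon$$
tends to zero in $L^2_{loc}(dx)$, locally uniformly in $t$ and $k$. By Fubini's theorem, there are a point $x_*$ and a sequence $\epsilon\to0$ along which $q_x^\epsilon(x_*,\cdot)$ converges in $L^2(0,T)$ for all $T$. Define $\Phi^\epsilon$ by $\Phi^\epsilon(x_*,0)=I$, by $\Phi^\epsilon_t=\mathsf V^\epsilon\Phi^\epsilon$ on $x=x_*$, and by $\Phi^\epsilon_x=\mathsf U^\epsilon\Phi^\epsilon$. The error $\Delta=\Phi_t^\epsilon-\mathsf V^\epsilon\Phi^\epsilon$ vanishes at $x_*$ and satisfies $\Delta_x=\mathsf U^\epsilon\Delta+\mathsf R^\epsilon\Phi^\epsilon$. By Gr\"onwall's inequality, $\Phi^\epsilon$ converges and $\Delta\to0$, locally uniformly in $(x,t,k)$. Normalizing the limit at the corner gives $\Phi$.

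The function $f$ is continuous, nowhere zero, and locally in $H^1$. The terms of $\mathsf V$ containing $q_x$ and $|q|^2$ form a skew-Hermitian matrix. Hence (\ref{lax}) gives
\begin{align}\label{length}
\partial_x|f|^2=2\eta\big(|f_1|^2-|f_2|^2\big),\qquad(\partial_t+v_k\partial_x)|f|^2=-8\eta\im(q\bar f_1f_2).
\end{align}
The right-hand sides are continuous, so $h$ is $C^1$. Since $\im\theta=\eta(x-v_kt)$, we obtain $h_x=-\rho$ and
$$|h_t+v_kh_x|\leq4|q|\sqrt{\eta\rho}\leq\frac{|s-v_k|}2\rho+\frac{8\eta}{|s-v_k|}|q|^2.$$
As $h_t+sh_x=h_t+v_kh_x-(s-v_k)\rho$, this proves $(a)$.

Let $\tilde m=e^{-i\theta}\Phi\psi_0$. It equals $m$ at $t=0$. By (\ref{length}), $\partial_t\log|\tilde m|$ is bounded, so $\tilde m$ is bounded for $x\geq0$ and $t\leq T$. Theorem \ref{xth}$(b)$ gives $\tilde m=c(t)m$. Now integrate
$$\partial_t\tilde m_2=(-2k\bar q+i\bar q_x)\tilde m_1-i|q|^2\tilde m_2$$
over $[X,X+1]\times[0,t]$ and let $X\to\infty$. This gives $c(t)=c(0)=1$.
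\end{proof}

Unless otherwise stated, $(h,\rho)$ will be the first pair in (\ref{pairs}) with $f=\Phi\psi_0$. Thus
$$h=-\log|m|^2=\int_x^\infty\rho\,dy\geq0,\qquad\rho=\frac{4\eta|\beta|^2}{|m|^2}.$$
One may think of $\rho$ as a positive phase space density which, by (\ref{key}), moves approximately with velocity $v_k$. On the boundary, (\ref{key}) with $s=0$ reads
\begin{align}\label{keyb}
\sgn(\xi)\,h_t(0,t,k)+2|\xi|\rho(0,t,k)\leq\frac{2\eta}{|\xi|}|g(t)|^2.
\end{align}

\subsection{Local decay}
The Dirichlet value controls the solution near the boundary, uniformly in time.

\begin{theorem}\label{decayth}
Let $\kappa>0$ and $\kappa\geq2M$. There is a constant $C_\kappa$, depending only on $\kappa$, such that for all $T>0$,
\begin{align}\label{decay}
\int_0^T\!\!\int_0^\infty e^{-4\kappa x}|q|^2\,dx\,dt\leq C_\kappa\Big(1+\int_0^T|g|^2dt\Big).
\end{align}
\end{theorem}
\begin{proof}
For $\eta\geq\kappa/2$ we have $|\alpha|\geq1/2$ by Theorem \ref{xth}$(a)$. So $w=\beta/\alpha$ is analytic there, $|w|^2\leq\rho/\eta$, and $h\leq-\log|\alpha|^2\leq\log4$. The function $\alpha(x,t,\cdot)$ is the function $a$ of the potential $q(\cdot,t)1_{(x,\infty)}$. Theorem \ref{xth}$(c)$ and Lemma \ref{rieszlemma}$(b)$ therefore give
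\begin{align}\label{trace}
\int_\R-\log|\alpha(x,t,\xi+i\kappa)|^2\,d\xi=\pi\int_x^\infty|q(y,t)|^2dy.
\end{align}

Fix $t$, take $\eta=\kappa$, and let $E(x)=\int_\R\log(1+|w|^2)\,d\xi$. Since $\log(1+|w|^2)=-\log|\alpha|^2-h$, equation (\ref{trace}) shows that $E$ is absolutely continuous with
$$E'=-\pi|q|^2+\int_\R\frac{4\kappa|w|^2}{1+|w|^2}\,d\xi\leq-\pi|q|^2+4\kappa E.$$
As $E\geq0$, it follows that
\begin{align}\label{plancherel}
\pi\int_0^\infty e^{-4\kappa x}|q|^2dx\leq E(0)\leq\int_\R|w(0,t,\xi+i\kappa)|^2d\xi.
\end{align}

Let $G=\int_0^T|g|^2dt$, and let $\mathcal N(k)$ be the norm of $w(0,\cdot,k)$ in $L^2(0,T)$. Integration of (\ref{keyb}) gives
\begin{align}\label{Nbound}
\mathcal N(k)^2\leq\frac{h(0,0,k)+h(0,T,k)}{2\eta|\xi|}+\frac G{\xi^2},\qquad\xi\neq0,\quad\eta\geq\kappa/2.
\end{align}
By (\ref{trace}), $\int h(0,t,\xi+i\kappa)\,d\xi\leq\pi M$. Hence $\int_{|\xi|\geq\kappa}\mathcal N(\xi+i\kappa)^2d\xi\leq C_\kappa(1+G)$.

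For $|\xi|\leq\kappa$ we use that $\mathcal N$ is the norm of an analytic function with values in a Hilbert space, so that $\mathcal N^{1/2}$ is subharmonic. On the disk of radius $\kappa/2$ about $\xi+i\kappa$, (\ref{Nbound}) bounds $\mathcal N^{1/2}$ by the integrable function $C_\kappa(1+G)^{1/4}|\re k|^{-1/2}$. The mean value inequality gives $\mathcal N(\xi+i\kappa)^2\leq C_\kappa(1+G)$. It remains to integrate (\ref{plancherel}) in $t$.
\end{proof}

\subsection{The spectral function $d(k)$}
We now construct the spectral function and the eigenfunction normalized at $t=\infty$.

\begin{theorem}\label{dth}
Suppose $g\in L^2(0,\infty)$. There is a function $d\in\cA$ such that:
\begin{enumerate}[$(a)$]
\item $m(0,t,k)\to(0,d(k))^T$ as $t\to\infty$, locally uniformly in $\C_+$.
\item $\sigma_d$ is carried by $\{v_k\geq0\}$.
\item $\tau_0(d)=0$.
\item There is an analytic map $\phi_0:D\to\C^2$ such that $\tilde\mu=e^{i\theta}\Phi\phi_0$ satisfies
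\begin{align}\label{mutilde}
|\tilde\mu|\leq e^{\eta\|g\|_2^2/|\xi|},\qquad\det(\tilde\mu,m)=d,\qquad x,t\geq0,\quad k\in D.
\end{align}
Moreover, $\tau_{k_0}(\phi_0)=0$ for every $k_0<0$.
\end{enumerate}
\end{theorem}
\begin{proof}
$(a)$ Let $\xi>0$. By (\ref{keyb}) and $h\geq0$, the function $h(0,t,k)$ has a limit $h_\infty(k)$ with
\begin{align}\label{hinfty}
h_\infty(k)\leq h(0,0,k)+2\eta\|g\|_2^2/\xi,
\end{align}
and $\int_0^\infty|\beta(0,t,k)|^2dt$ is locally bounded in $k$. So $\beta(0,t_n,\cdot)\to0$ in $L^2$ of a disk for some $t_n\to\infty$. By Montel's theorem we may assume that $m(0,t_n,\cdot)$ converges in $\C_+$. The limit has the form $(0,d)^T$, where $|d|\leq1$ and $|d-1|\leq M/(2\eta)$. Thus $d\in\cA$.

Let $m_*$ be any other limit point as $t\to\infty$. For $\xi>0$ we have $|m_*|^2=e^{-h_\infty}=|d|^2$. An analytic map of constant length is constant, so $m_*/d$ is a constant unit vector. Its second component is $1$, as we see by letting $\eta\to\infty$. Hence $m_*=(0,d)^T$.

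$(b)$ Let $\xi>0$ and integrate (\ref{key}), with $s=-2\xi$, along the segment from $(2\xi t_0,0)$ to $(0,t_0)$:
$$h(0,t_0,k)\leq h(2\xi t_0,0,k)+\frac{4\eta}\xi\int_0^{t_0}|q(2\xi(t_0-t),t)|^2dt.$$
The average of the last integral over $T\leq t_0\leq2T$ is at most $M/\xi$. Letting $T\to\infty$ gives $-\log|d|^2\leq4M\eta/\xi^2$, and Lemma \ref{rieszlemma}$(c)$ applies.

$(c)$ Suppose that $\tau_0(d)=c>0$, and let $\zeta=-1/k$. By Lemma \ref{typelemma}, $e^{-ic\zeta}d$ is bounded for $\im\zeta\geq1$. By (\ref{hinfty}), $|\psi_0|\leq C|d|$ on the ray $\xi=\eta$, that is, for $\arg\zeta=3\pi/4$. This ray divides $\{\im\zeta>1\}$ into two sectors of opening less than $\pi$. The function $e^{-ic\zeta}\psi_0$ has exponential type in these sectors and is bounded on their sides. By the Phragm\'en--Lindel\"of theorem it is bounded. Hence $\tau_0(\psi_0)\geq c$, contrary to Theorem \ref{xth}$(d)$.

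$(d)$ Let $\phi^T$ be the solution of the Lax pair for which $e^{i\theta}\phi^T$ equals the first coordinate vector at $(x,t)=(0,T)$. It is entire in $k$, and $\det(\phi^T,\Phi\psi_0)=\alpha(0,T,k)$. Let $k\in D$ and apply Theorem \ref{tth}$(a)$ to the second pair in (\ref{pairs}). We integrate (\ref{keyb}) backward from $T$ and then use $h_x\leq0$. This gives
$$|e^{i\theta}\phi^T|\leq e^{\eta\|g\|_2^2/|\xi|},\qquad x\geq0,\quad0\leq t\leq T.$$
Let $\phi_0$ be a locally uniform limit of $\phi^T(0,0,\cdot)$ along a sequence $T\to\infty$. Then (\ref{mutilde}) holds.

By $(a)$ and (\ref{mutilde}), $\tilde\mu_1(0,t,k)\to1$ as $t\to\infty$ if $d(k)\neq0$. By Vitali's theorem this holds throughout $D$. Since $\tau_{k_0}(\tilde\mu_1(0,t,\cdot))\geq\tau_{k_0}(\phi_0)$ for each $t$, Lemma \ref{typelemma} gives $\tau_{k_0}(\phi_0)=0$.
\end{proof}

\section{The NLS equation in the quarter plane}\label{qsec}
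\begin{theorem}\label{qth}
Let $q$ be a quarter plane solution with $q(0,\cdot)\in L^2(0,\infty)$. Let $Z$ be the family of zeros of $d$, repeated according to multiplicity. Then:
\begin{enumerate}[$(a)$]
\item There is a soliton train $S$ with spectrum $Z$ such that
$$\lim_{t\to\infty}\ \sup_{x\in\R}|q(x,t)-S(x,t)|=0.$$
\item As $t\to\infty$, the measures $t|q(tv,t)|^2dv$ converge weakly to
$$\sum_{z\in Z}4(\im z)\,\delta_{v_z}+\varrho,$$
where $\varrho$ is the image of $\nu_d$ under $k\mapsto v_k$. All $v_z$ are nonnegative, and $\varrho$ is carried by $(0,\infty)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We divide the argument into six claims.

\claim{1} $q(\cdot,t)\to0$ locally uniformly as $t\to\infty$.

\pfclaim{1} Let $\omega\in C_c^\infty(0,\infty)$. The function $t\mapsto\int q\omega\,dx$ is Lipschitz by (\ref{nls}) and square integrable by (\ref{decay}), so it tends to zero. Since $q(\cdot,t)$ is bounded in $H^1(0,\infty)$, the claim follows by compactness.\done

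In the next two claims we consider sequences with
\begin{align}\label{seq}
t_n,x_n\to\infty,\qquad x_n/t_n\to v\in[0,\infty],\qquad q(x_n+\cdot,t_n)\to Q\ \text{ locally uniformly}.
\end{align}
Then $Q\in L^2(\R)$. By Theorem \ref{xth}$(e)$, we may assume that
\begin{align}\label{mlimit}
m(x_n+x,t_n,k)\to A(k)m_Q(x,k),\qquad|A|\leq1.
\end{align}
For large $n$, $|m(x_n+x,t_n,k)|\geq|m(0,t_n,k)|$. Letting $n\to\infty$ and then $x\to-\infty$, we find
\begin{align}\label{divides}
|d|\leq|Aa_Q|.
\end{align}
Hence $A$ and $d/(Aa_Q)$ belong to $\cA$.

\claim{2} $\sigma_{Aa_Q}$ is carried by $\{v_k\geq v\}$, and $\sigma_{d/A}$ is carried by $\{v_k\leq v\}$.

\pfclaim{2} For $v=0$, the first statement follows from (\ref{divides}) and Theorem \ref{dth}$(b)$. Let $v>0$ and $v_k<v$. Choose $s>\max(0,v_k)$ and $\delta>0$ with $s+2\delta<v$. Fix $x$. For large $n$ and $\delta t_n\leq y\leq2\delta t_n$, we have $y+st_n\leq x_n+x$. The monotonicity of $h$ in $x$ and (\ref{key}) give
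$$h(x_n+x,t_n,k)\leq h(y,0,k)+\frac{8\eta}{s-v_k}\int_0^{t_n}|q(y+st,t)|^2dt.$$
The average of the integral over $y$ is at most $M/\delta$. Letting $n\to\infty$ and then $x\to-\infty$, we obtain
$$-\log|Aa_Q|^2\leq\frac{8M\eta}{\delta(s-v_k)}.$$

Now let $v_k>v$ and $d(k)\neq0$. Choose $s<v_k$ and $\delta\in(0,1/2)$ with $s(1-2\delta)>v$. For large $n$ and $\delta t_n\leq t_0\leq2\delta t_n$, we have $s(t_n-t_0)\geq x_n+x$. Integrating (\ref{key}) along the line of speed $s$ from $(0,t_0)$ gives
$$h(x_n+x,t_n,k)\geq h(0,t_0,k)-\frac{8\eta}{v_k-s}\int_{t_0}^{t_n}|q(s(t-t_0),t)|^2dt.$$
The average of the integral over $t_0$ is at most $M/(s\delta)$. Letting $n\to\infty$ and then $x\to+\infty$, we obtain
$$-\log|d/A|^2\leq\frac{8M\eta}{s\delta(v_k-s)}.$$
This extends to the zeros of $d$ by continuity. In both cases the same $s$ and $\delta$ work for an open interval of values of $\xi$, so Lemma \ref{rieszlemma}$(c)$ applies.\done

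\claim{3} Either $Q=0$, or $v<\infty$ and $Q$ is a bound state of velocity $v$.

\pfclaim{3} The measure $\sigma_{a_Q}$ is dominated by both measures in Claim 2, so it is carried by $\{v_k=v\}$. If $v=\infty$, then $Q=0$ by Theorem \ref{xth}$(c)$. Otherwise $\nu_{a_Q}$ is a multiple of the point mass at $k_0=-v/4$. Write $\tau=\tau_{k_0}$. By (\ref{riesz}), $\nu_{a_Q}(\{k_0\})\leq2\tau(a_Q)$, so it suffices to show that $\tau(a_Q)=0$. For $v=0$ this follows from (\ref{divides}) and Theorem \ref{dth}$(c)$.

Let $v>0$. We work in a disk of radius less than $|k_0|$ tangent to $\R$ at $k_0$. There $\tilde\mu$ is bounded uniformly in $x$ and $t$. As in the proof of Theorem \ref{xth}$(e)$, we may assume that $\tilde\mu(x_n+x,t_n,k)\to B(k)\mu_Q(x,k)$ with $B$ bounded and analytic. By (\ref{mutilde}), $d=ABa_Q$, whence
\begin{align}\label{tausum}
\tau(d)=\tau(AB)+\tau(a_Q)<\infty.
\end{align}

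Each of the four vector functions $\psi_0$, $\phi_0$, $m_Q(0,\cdot)$, $\mu_Q(0,\cdot)$ has $\tau=0$. For each of them, the linear functionals on $\C^2$ which map it to a function with $\tau>0$ form a proper subspace. Choose a functional $\ell$ outside these four subspaces, and put
$$F_n=\ell(\psi_0)\,\ell(\tilde\mu(x_n,t_n,\cdot)),\qquad G_n=\ell(\phi_0)\,\ell(m(x_n,t_n,\cdot)),\qquad\theta_n=kx_n+2k^2t_n.$$
The vector $\ell(\psi_0)\phi_0-\ell(\phi_0)\psi_0$ equals $\det(\phi_0,\psi_0)=d$ times a constant vector. Applying $e^{i\theta_n}\Phi(x_n,t_n,k)$ and then $\ell$, we see that
$$H_n:=F_n-e^{2i\theta_n}G_n$$
is $d$ times an entire function. Thus $\tau(H_n)\geq\tau(d)$.

Let a prime denote the derivative with respect to $\zeta=-1/(k-k_0)$, and define
$$W_n=F_n'G_n-F_nG_n'-2i\theta_n'F_nG_n=H_n'G_n-H_n(G_n'+2i\theta_n'G_n).$$
Here $\theta_n'=(k-k_0)^2(x_n+4kt_n)$. The second expression and Lemma \ref{typelemma} show that $\tau(W_n)\geq\tau(d)$ for each $n$. The first expression contains no exponentials. In a smaller disk $F_n,G_n,F_n',G_n'$ are uniformly bounded, so $W_n/t_n$ converges boundedly to
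$$-8i(k-k_0)^3\,\ell(\psi_0)\,\ell(\phi_0)\,\ell(m_Q(0,\cdot))\,\ell(\mu_Q(0,\cdot))\,AB.$$
Lemma \ref{typelemma} now gives $\tau(AB)\geq\tau(d)$. By (\ref{tausum}), $\tau(a_Q)=0$.\done

We next use the profile decomposition \cite[Proposition 3.1]{HK}. A bounded sequence $f_n$ in $H^1(\R)$ has a subsequence for which there are at most countably many nonzero $Q_l\in H^1(\R)$ and points $x_n^l$ such that $|x_n^l-x_n^{l'}|\to\infty$ for $l\neq l'$ and
\begin{align}\label{profile}
\lim_{L\to\infty}\limsup_{n\to\infty}\Big\|f_n-\sum_{l\leq L}Q_l(\cdot-x_n^l)\Big\|_\infty=0.
\end{align}
(In \cite{HK} the norm is that of $L^p$, $2<p<\infty$; the remainders are bounded in $H^1$, so (\ref{profile}) follows by interpolation.) In particular, $f_n(x_n^l+\cdot)\to Q_l$ locally uniformly.

Given $t_n\to\infty$, we apply this to the function $f_n$ which equals $q(x,t_n)$ for $x\geq0$ and $g(t_n)e^x$ for $x<0$. By Claim 1, $g(t_n)\to0$ and $x_n^l\to+\infty$. After a diagonal extraction, (\ref{seq}) and (\ref{mlimit}) hold for each $l$. By Claim 3, $Q_l$ is a bound state of velocity $\lim x_n^l/t_n$.

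\claim{4} The collection $\{Q_l\}$ is adapted to $Z$.

\pfclaim{4} Fix $\epsilon>0$, and let $L$ be so large that the $\limsup$ in (\ref{profile}) is less than $\epsilon/2$. It suffices to show that $d$ and $\prod_{l\leq L}a_{Q_l}$ have the same zeros, with multiplicity, in $\{\eta>\epsilon\}$.

Fix $k$ with $\eta>\epsilon$ and $d(k)\neq0$. By (\ref{divides}), the functions $A$ and $a_Q$ of each profile are nonzero at $k$. For all large $\Lambda$ we therefore have
$$\sum_{l\leq L}\sup_{|x|\geq\Lambda}|Q_l|<\frac\epsilon2,\qquad|\beta_{Q_l}(-\Lambda,k)|<|\alpha_{Q_l}(-\Lambda,k)|\quad(l\leq L).$$
Let $t=t_n$ with $n$ large, and remove from $[0,\infty)$ the intervals $|x-x_n^l|<\Lambda$, $l\leq L$. At most $L+1$ intervals $J$ remain, and $|q|<\epsilon$ on each of them. The ratio $w=\beta/\alpha$ satisfies $|w|<1$ near the right end of $J$, by (\ref{mlimit}) or because $w\to0$ at $+\infty$. By (\ref{ode}),
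\begin{align}\label{riccati}
\partial_x\log(1+|w|^2)=\rho+2\re(\bar qw),\qquad\rho=\frac{4\eta|w|^2}{1+|w|^2}.
\end{align}
At a point of $J$ where $|w|=1$ this derivative is at least $2(\eta-\epsilon)>0$. There can be no rightmost such point, so $|w|<1$ throughout $J$. Consequently $2|qw|\leq\rho/2+|q|^2/\eta$, and integration of (\ref{riccati}) gives $\int_J\rho\,dx\leq2\log2+2M/\epsilon$.

By (\ref{mlimit}), the integral of $\rho$ over the $l$th removed interval tends to
$$\log|m_{Q_l}(\Lambda,k)|^2-\log|m_{Q_l}(-\Lambda,k)|^2.$$
Also $\int_0^\infty\rho\,dx=h(0,t_n,k)\to-\log|d(k)|^2$. Letting $n\to\infty$ and then $\Lambda\to\infty$, we obtain
$$0\leq\log\Big|\frac1{d(k)}\prod_{l\leq L}a_{Q_l}(k)\Big|^2\leq(L+1)\Big(2\log2+\frac{2M}\epsilon\Big).$$
The bounds do not depend on $k$, so the quotient has neither zeros nor poles in $\{\eta>\epsilon\}$.\done

\claim{5} Statement $(a)$ holds.

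\pfclaim{5} Let $\mathcal E(t)$ be the infimum, over all collections adapted to $Z$, of the sum of $\|q(\cdot,t)-\sum_lQ_l\|_\infty$ and (\ref{defect}). Given $t_n\to\infty$, pass to the subsequence constructed above and test with $\{Q_l(\cdot-x_n^l)\}$. This collection is adapted to $Z$ by Claim 4, and $\sum_l\|Q_l\|_\infty<\infty$ by (\ref{supbound}). So (\ref{profile}) shows that the first term tends to zero. Each term of (\ref{defect}) tends to zero, and by dominated convergence so does their sum. Hence $\mathcal E(t_n)\to0$ along a subsequence of any given sequence, which means that $\mathcal E(t)\to0$. For each $t$, choose a collection within $1/t$ of the infimum.\done

\claim{6} Statement $(b)$ holds.

\pfclaim{6} For $k=i\eta$, (\ref{ode}) gives $2\eta\beta=\beta_x-q\alpha$. We insert this in (\ref{volterra}) and integrate by parts:
$$2\eta(1-\alpha)=\int_x^\infty|q|^2\alpha\,dy+\bar q\beta+\int_x^\infty\bar q_y\beta\,dy.$$
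Since $\|\beta\|_2$, $\|\beta\|_\infty$, and $\|\alpha-1\|_\infty$ are $O(1/\eta)$, we have, uniformly for $x,t\geq0$,
\begin{align}\label{largek}
2\eta\big(1-\alpha(x,t,i\eta)\big)=\int_x^\infty|q(y,t)|^2dy+O(1/\eta).
\end{align}
Taking $x=0$ shows that $\|q(\cdot,t)\|_2^2\to\|\sigma_d\|$.

Let $v>0$ satisfy $\sigma_d\{v_k=v\}=0$. Given $t_n\to\infty$, put $x_n=vt_n$ and pass to a subsequence such that (\ref{seq}) and (\ref{mlimit}) hold. The measure $\sigma_{a_Q}\leq\sigma_d$ is carried by $\{v_k=v\}$, so $Q=0$ and $\alpha(x_n,t_n,\cdot)\to A$. By Claim 2, $\sigma_A$ is the restriction of $\sigma_d$ to $\{v_k>v\}$. Thus (\ref{largek}) gives
$$\int_{vt_n}^\infty|q(y,t_n)|^2dy\to\|\sigma_A\|=\sigma_d\{v_k>v\}.$$
This proves the weak convergence. The remaining assertions follow from Theorem \ref{dth}$(b),(c)$.
\end{proof}

\section{The NLS equation with a step or a barrier}\label{stepsec}
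Let $V$ and $\gamma$ be real functions of bounded variation which equal $V_\pm$ and $\gamma_\pm>0$ for $\pm x\geq R$. For $u_0\in H^1(\R)$, equation (\ref{main}) has a unique solution $u\in C(\R;H^1)\cap C^1(\R;H^{-1})$ with $u(\cdot,0)=u_0$, and this solution conserves mass and energy \cite[Section 3.5]{Ca}. By the Gagliardo--Nirenberg inequality it is bounded in $H^1(\R)$.

\begin{theorem}\label{mainth}
Let $u_0\in H^1(\R)$, and suppose that one of the following holds:
\begin{enumerate}[$(i)$]
\item \emph{(Step)} $V$ is nonincreasing, $V_->V_+$, and $\gamma$ is nondecreasing.
\item \emph{(Barrier)} $V$ is nondecreasing on $(-\infty,0)$ and nonincreasing on $(0,\infty)$, $V(0+)>V_+$, $\gamma$ is constant, and $\gamma\|u_0\|_2^2\leq\epsilon_V$. Here $\epsilon_V>0$ depends only on $V$.
\item $\int_0^\infty\max_{|x|\leq R}|u(x,t)|^2\,dt<\infty$.
\end{enumerate}
Then there are soliton trains $S^\pm$, with spectra $Z^\pm\subset\{v_k\geq0\}$, such that (\ref{resolution}) holds. Moreover, as $t\to\infty$, the measures $t|u(tv,t)|^2dv$ converge weakly to
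$$\sum_\pm\sum_{z\in Z^\pm}\frac{4\im z}{\gamma_\pm}\,\delta_{\pm v_z}+\varrho,$$
where $\varrho$ is a finite nonnegative measure with $\varrho(\{0\})=0$.
\end{theorem}
\begin{proof}
The functions
$$q_\pm(x,t)=\sqrt{\gamma_\pm}\,e^{iV_\pm t}u(\pm(R+x),t),\qquad x,t\geq0,$$
are quarter plane solutions.

\claim{1} The conclusions hold under $(iii)$.

\pfclaim{1} Theorem \ref{qth} applies to $q_\pm$. A fixed translation and a factor $e^{-iV_\pm t}$ map soliton trains to soliton trains with the same spectrum. Finally, $u\to0$ uniformly on $[-R,R]$, by the argument in Claim 1 of Section \ref{qsec}.\done

We derive $(iii)$ from $(i)$ and from $(ii)$ by a virial identity. Let $\chi\in W^{2,\infty}(\R)$ be real and put $P_\chi(t)=\int\chi\im(\bar uu_x)\,dx$. This is a bounded function of $t$. With $F=(V-2\gamma|u|^2)u$,
$$\frac{dP_\chi}{dt}=\int\Big(2\chi'|u_x|^2+\chi''\re(\bar uu_x)+\re\big[\bar F(2\chi u_x+\chi'u)\big]\Big)dx.$$
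Indeed, this holds after mollification in $x$, and all terms are continuous in $(u,F)\in H^1\times L^2$. The last term of the integrand equals
$$V(\chi|u|^2)_x-\gamma(\chi|u|^4)_x-\gamma\chi'|u|^4.$$
For $\chi=1$ we obtain
\begin{align}\label{momentum}
\frac{dP_1}{dt}=-\int|u|^2dV+\int|u|^4d\gamma.
\end{align}
If $\chi'=e^{-2\varphi}$, we put $p=e^{-\varphi}u$, as in \cite{KMM,CM}, and obtain
\begin{align}\label{virial}
\frac{dP_\chi}{dt}=\int\Big(2|p_x|^2+\varphi'(|p|^2)_x-\gamma|u|^2|p|^2\Big)dx-\int\chi|u|^2dV+\int\chi|u|^4d\gamma.
\end{align}

\claim{2} Under $(i)$, condition $(iii)$ holds.

\pfclaim{2} By (\ref{momentum}), $\int_0^\infty\!\int|u|^2\,|dV|\,dt<\infty$. Since $dV\neq0$, there is a point $x_0$ with $u(x_0,\cdot)\in L^2(0,\infty)$. After a translation and an enlargement of $R$, we may assume that $x_0=0$.

Fix $\kappa$ so large that Theorem \ref{decayth} applies to $q_\pm$. Let $K=\sup_{x,t}|\gamma||u|^2$, $N\geq K+2$, and $I=(-R-1,R+1)$. Let $\varphi$ be the even function with $\varphi(0)=0$ and
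$$\varphi'(x)=2\kappa+N\max(R+1-x,0),\qquad x>0,$$
and let $\chi(x)=\int_{-\infty}^xe^{-2\varphi}dy$. The last two terms in (\ref{virial}) are nonnegative, and
$$\int\varphi'(|p|^2)_x\,dx=N\int_I|p|^2dx-2\varphi'(0+)|u(0,t)|^2.$$
Integrating (\ref{virial}), we find a constant $C_N$, independent of $T$, such that
\begin{align}\label{inside}
2\int_0^T\|p\|_{H^1(I)}^2dt\leq C_N+K\int_0^T\!\!\int_{\R\setminus I}|p|^2dx\,dt.
\end{align}
Outside $I$ we have $e^{-2\varphi(x)}=e^{-N}e^{-2\varphi(R)}e^{-4\kappa(|x|-R)}$. So (\ref{decay}) and the Sobolev inequality give
\begin{align*}
\int_0^T\!\!\int_{\R\setminus I}|p|^2dx\,dt&\leq Ce^{-N}\Big(1+\sum_\pm\int_0^T|p(\pm R,t)|^2dt\Big)\\
&\leq Ce^{-N}\Big(1+\int_0^T\|p\|_{H^1(I)}^2dt\Big),
\end{align*}
with $C$ independent of $N$ and $T$. For large $N$ the last integral is absorbed by the left side of (\ref{inside}). Hence $u\in L^2((0,\infty);H^1(I))$.\done

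\claim{3} Under $(ii)$, condition $(iii)$ holds.

\pfclaim{3} Let $0<\kappa\leq1$, $\varphi=2\kappa|x|$, and $\chi(x)=\int_0^xe^{-2\varphi}dy$. Put $Y(t)=\max_{|x|\leq R}|p|^2$. We have $-\chi\,dV\geq e^{-4R}|x|\,|dV|$, and the measure on the right is not zero. Also $Y\leq2|u(y,t)|^2+4R\|p_x\|_2^2$ for $|y|\leq R$. Hence there is a $c>0$, independent of $\kappa$ and $u$, such that
$$cY\leq\|p_x\|_2^2-\int\chi|u|^2dV.$$
Fix $\kappa=\min(1,c/8)$. Then $\int\varphi'(|p|^2)_x\,dx=-4\kappa|p(0,t)|^2\geq-cY/2$.

Let $M_0=\gamma\|u_0\|_2^2$, and assume that $M_0\leq\kappa/2$. The nonlinear term in (\ref{virial}) is bounded by $M_0\|p\|_\infty^2\leq\|p_x\|_2^2+M_0\|p\|_2^2$. We integrate (\ref{virial}) and apply (\ref{decay}) to $q_\pm$:
$$\frac c2\int_0^TY\,dt\leq C+M_0\int_0^T\|p\|_2^2\,dt\leq C+2M_0(R+C_\kappa)\int_0^TY\,dt.$$
The claim follows with $\epsilon_V=\min\{\kappa/2,\ c/(8R+8C_\kappa)\}$.
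\end{proof}

\begin{remark}
The mass restriction in $(ii)$ cannot simply be dropped, since standing waves can sit on top of a barrier \cite{FW}. If $V(x)$ is replaced by $\lambda^2V(\lambda x)$, scaling shows that $\epsilon_V$ may be replaced by $\lambda\epsilon_V$. Thus any given datum is covered when the barrier is sufficiently high and thin.
\end{remark}

\begin{remark}
Of the radiation we prove only that it tends to zero uniformly and that its mass has the limiting velocity distribution $\varrho$. We do not obtain a rate or a modified scattering formula. The proof also uses that (\ref{main}) is exactly integrable for large $|x|$. It does not cover the translation invariant perturbation which serves as the model in \cite[Problem 12]{De}.
\end{remark}

\appendix
\section{Bounded analytic functions in a half-plane}
By the Nevanlinna factorization \cite[Theorems 9 and 10]{dB}, every analytic $f\not\equiv0$ in $\C_+$ with $|f|\leq1$ has a unique representation (\ref{riesz}) with an additional term $2c\eta$ on the right, where
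\begin{align}\label{meantype}
c=\liminf_{\eta\to\infty}\frac1\eta\log\frac1{|f(i\eta)|}\geq0.
\end{align}
The zeros, the measure $\nu_f$, and the number $c$ are additive under multiplication of functions.

\begin{lemma}\label{rieszlemma}
Let $f\in\cA$.
\begin{enumerate}[$(a)$]
\item Equation (\ref{riesz}) holds, and $\|\sigma_f\|=\lim_{\eta\to\infty}\eta\log|f(i\eta)|^{-2}<\infty$.
\item If $\im z_j\leq\kappa$ for all $j$, then $\int_\R\log|f(\xi+i\kappa)|^{-2}d\xi=\pi\|\sigma_f\|$.
\item If $-\log|f|^2\leq C\eta$ for all $k\in\C_+$ with $\xi$ in an open interval $J$, then $\sigma_f\{\xi\in J\}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $c=0$. The $j$th term of (\ref{riesz}) equals $\log(1+4\eta\im z_j/|k-z_j|^2)$. Put $k=i\eta$, multiply by $\eta$, and let $\eta\to\infty$. Fatou's lemma shows that $\sigma_f$ is finite, and dominated convergence gives $(a)$. The integral of the $j$th term over $\xi$ is $4\pi\min(\eta,\im z_j)$, which gives $(b)$. In $(c)$, $f$ has no zeros above $J$, and $\nu_f(J)=0$ by the Stieltjes inversion formula.
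\end{proof}

\begin{lemma}\label{typelemma}
Let $\Omega\subset\C_+$ be a disk tangent to $\R$ at $k_0$, so that $\zeta=-1/(k-k_0)$ maps $\Omega$ onto a half-plane $\{\im\zeta>y_0\}$. Write $\tau=\tau_{k_0}$, and let $f,\tilde f$ be bounded analytic scalar functions in $\Omega$.
\begin{enumerate}[$(a)$]
\item $\tau(f\tilde f)=\tau(f)+\tau(\tilde f)$, and $0\leq\tau(f)<\infty$ unless $f\equiv0$.
\item For $0\leq c<\infty$, we have $\tau(f)\geq c$ if and only if $|f|\leq\|f\|_\infty e^{-c(\im\zeta-y_0)}$ in $\Omega$.
\item The condition $\tau\geq c$ is preserved under sums and under pointwise limits of uniformly bounded sequences.
\item For $\im\zeta>y_0+1$ we have $|df/d\zeta|\leq\|f\|_\infty$, and $\tau(df/d\zeta)\geq\tau(f)$.
\end{enumerate}
For a vector valued function, $\tau$ is the minimum of its values on the components.
\end{lemma}
\begin{proof}
Apply the factorization to $f/\|f\|_\infty$ in the variable $\zeta-iy_0$. The number (\ref{meantype}) is then $\tau(f)$. This gives $(a)$, and dropping the other nonnegative terms gives $(b)$. Statement $(c)$ follows from $(b)$, and $(d)$ follows from $(b)$ and Cauchy's estimate on disks of radius one. The last statement follows from the definition.
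\end{proof}

\end{document}
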